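\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=.85in]{geometry}
\providecommand{\abs}[1]{\left\vert#1\right\vert}
\providecommand{\norm}[1]{\left\Vert#1\right\Vert}
\providecommand{\br}[1]{\langle #1 \rangle}
\def\p{\partial}\def\dt{\partial_t}\def\ls{\lesssim}\def\gs{\gtrsim}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\sg{\mathbb{D}}
\def\cL{\mathcal{L}}\def\cN{\mathcal{N}}\def\cK{\mathcal{K}}\def\cP{\mathcal{P}}
\def\cG{\mathcal{G}}\def\cE{\mathcal{E}}\def\cU{\mathcal{U}}
\def\bA{\mathbb{A}}\def\bB{\mathbb{B}}\def\ep{\varepsilon}
\DeclareMathOperator{\diverge}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\title[Saturation of the long-wave instability]{Nonlinear saturation of the long-wave instability of viscous free boundary flow down an inclined plane}
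\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q30, 35R35, 76E30; Secondary: 76E17, 76D45, 76A20}
\keywords{Free boundary problems, viscous surface waves, falling films, nonlinear saturation}

\begin{document}

\begin{abstract}
We study the three-dimensional free boundary Navier--Stokes equations on an inclined plane when the steady shear flow is linearly unstable. Let $\delta>0$ measure the excess of the Reynolds number over the critical value of Benjamin and Yih. For small $\delta$ we prove that all sufficiently small periodic perturbations exist globally in time and that their root mean square amplitude never exceeds $C\delta$. The constant does not depend on the periods, which may be so long that the number of unstable modes tends to infinity as $\delta\to0$. The theorem holds under two conditions on the linear dispersion relation at the threshold. We verify both for every inclination in $[12^\circ,90^\circ)$ when the surface tension is large enough. The proof reduces the problem exactly to a nonlocal equation for the free surface and then adds to the energy a cubic term whose time derivative is coercive.
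\end{abstract}

\maketitle

\section{Introduction}

\subsection{Free boundary Navier--Stokes equations}

A layer of incompressible viscous fluid runs down a rigid plane inclined at an angle $\theta\in(0,\pi/2)$. We choose units in which the density, the viscosity and the mean depth equal one. In coordinates aligned with the plane, gravity is $\gamma e_1-ge_3$, with $\gamma,g>0$ and $\tan\theta=\gamma/g$. The flow is periodic, with cross section $\Sigma=(\R/L_1\mathbb Z)\times(\R/L_2\mathbb Z)$, and fills
\[
\Omega(t)=\{(x,y)\in\Sigma\times\R : 0<y<1+\eta(t,x)\},\qquad \int_\Sigma\eta=0 .
\]
The velocity $\mathbf u$, the pressure $\mathbf p$ and the surface function $\eta$ satisfy
\begin{equation}\label{ns}
\begin{cases}
\dt\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla\mathbf p=\Delta\mathbf u+\gamma e_1-ge_3,\quad \diverge\mathbf u=0&\text{in }\Omega(t)\\
(\mathbf pI-\sg\mathbf u)\mathbf n=-\sigma\mathfrak H(\eta)\mathbf n,\quad \dt\eta=\mathbf u\cdot\mathbf n&\text{on }\{y=1+\eta\}\\
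\mathbf u=0&\text{on }\{y=0\}.
\end{cases}
\end{equation}
Here $\sg\mathbf u=\nabla\mathbf u+\nabla\mathbf u^T$, $\mathbf n=(-\nabla\eta,1)$, $\mathfrak H(\eta)=\diverge(\nabla\eta/\abs{\mathbf n})$, and $\sigma>0$ is the surface tension.

\subsection{The steady shear solution and its instability}

The system has the steady solution
\[
\mathbf u=U(y)e_1,\qquad U(y)=\gamma(y-y^2/2),\qquad \mathbf p=g(1-y),\qquad\eta=0,
\]
known as Nusselt flow, with Reynolds number $R=\gamma/2$. Benjamin \cite{Benj} and Yih \cite{Yih} found that long waves of wave number $k_1$ travel with speed $\gamma$ and grow at the rate $\delta k_1^2$, where
\begin{equation}\label{delta}
\delta=\frac{2\gamma^2}{15}-\frac g3=\frac{4\gamma}{15}\Big(R-\frac54\cot\theta\Big).
\end{equation}
This paper is about what happens when $\delta>0$. In a long domain many modes then grow at once. The question is whether the nonlinearity stops the growth at a small amplitude, or whether an infinitesimal disturbance can lead to large waves and possibly to a singularity of the free surface.

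\subsection{Eulerian perturbation}

We write $\mathbf u=Ue_1+u$ and $\mathbf p=g(1-y)+p$, and we let the coordinate $x_1$ travel with speed $\gamma$. With $u=(u_h,u_3)$ and $S=e_1\otimes e_3+e_3\otimes e_1$, the system \eqref{ns} becomes
\begin{equation}\label{pert}
\begin{cases}
\dt u+(U-\gamma)\p_1u+U'u_3e_1+u\cdot\nabla u+\nabla p=\Delta u,\quad\diverge u=0&\text{in }\Omega(t)\\
(pI-\sg u)\mathbf n=(g\eta-\sigma\mathfrak H(\eta))\mathbf n-\gamma\eta S\mathbf n&\text{on }\{y=1+\eta\}\\
\dt\eta+\diverge Q=0,\quad Q=\int_0^{1+\eta}u_h\,dy-\gamma(\eta/2+\eta^3/6)e_1&\text{on }\Sigma\\
u=0&\text{on }\{y=0\}.
\end{cases}
\end{equation}

\subsection{Previous work}

Global existence for \eqref{ns} is well understood near a stable equilibrium. For a horizontal layer it goes back to Beale \cite{Be84}, and for inclined periodic flow to Nishida--Teramoto--Win \cite{NTW}. Our starting point is the paper of Tice \cite{Tice}, who proved asymptotic stability of the shear flow in three dimensions for small $\gamma$, with and without surface tension, and who observed that for larger $\gamma$ the shear may feed energy into the perturbation. Uecker \cite{Ue} found the long-time asymptotics of localized two-dimensional perturbations in the spectrally stable case. Ueno--Iguchi \cite{UI} justified thin film approximations at small Reynolds number.

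In the unstable regime the rigorous results concern special solutions. Nishida--Teramoto--Yoshihara \cite{NTY} studied Hopf bifurcation under spectral assumptions, and Abraham--Wheeler \cite{AW} recently constructed global branches of periodic roll waves. See also the bores of Stevenson--Tice \cite{ST}. General solutions have been studied through formally derived models, such as those of Benney \cite{Benn} and Topper--Kawahara \cite{TK}. The models do not give a uniform answer to our question: solutions of Benney's equation are observed numerically to blow up in part of the unstable regime \cite{PMP}. We know of no earlier global existence theorem for \eqref{ns} that covers all small perturbations in the presence of arbitrarily many unstable modes.

For pattern forming systems whose amplitude equation is of Ginzburg--Landau type, Schneider \cite{Sch} obtained global existence beyond the threshold by transferring an absorbing set from the amplitude equation. That method is not available here. At fixed inclination and surface tension the leading order amplitude equation is the Korteweg--de Vries equation, which is conservative and has no absorbing set.

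\subsection{Reformulation in flattened coordinates}

Fix a radial $\varrho\in C_c^\infty(\R^2)$ with integral one. For $0<z<1$ set
\[
\check\eta(t,x,z)=z\int\eta(t,x+(1-z)x')\varrho(x')\,dx',\qquad\Phi(t,x,z)=(x,z+\check\eta),\qquad \mathcal A=\frac{\nabla\Phi}{\det\nabla\Phi}.
\]
As in \cite{Be84}, we define $v$ by $u\circ\Phi=\mathcal Av$. Then $\diverge v=0$, so $v_3=-\diverge\int_0^zv_h$, and $\int_0^{1+\eta}u_h\,dy=\int_0^1v_h\,dz$. Our unknown is $W=(v_h,\eta)$. We treat test functions in the same way. Given $\varphi_h$ vanishing at $z=0$, put $\varphi_3=-\diverge\int_0^z\varphi_h$ and $\phi\circ\Phi=\mathcal A\varphi$, so that $\phi\cdot\mathbf n=\varphi_3$ on the surface. The momentum equation and the stress condition take the weak form
\begin{multline}\label{weak}
\int_{\Omega(t)}\big(\dt u+(U-\gamma)\p_1u+U'u_3e_1+u\cdot\nabla u\big)\cdot\phi+\tfrac12\sg u:\sg\phi\\
+\int\big[(g\eta-\sigma\mathfrak H(\eta))\varphi_3-\gamma\eta S\mathbf n\cdot\phi\big]_{\rm surface}\,dx=0 .
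\end{multline}

\section{Main results and discussion}

\subsection{Notation and definitions}

We write $a\ls b$ for $a\le Cb$. The constant may depend on the threshold point fixed below, but never on $\delta$, $L_1$, $L_2$ or time. We write $\br{k}=(1+\abs k^2)^{1/2}$.

Let $V=\{v_h\in H^1((0,1);\C^2):v_h(0)=0\}$, with antidual $V^*$. Given $k\in\R^2$, we identify $v_h\in V$ with $v=(v_h,-ik\cdot\int_0^zv_h)$. We set $a_k(v,\varphi)=\frac12\int_0^1\sg v:\overline{\sg\varphi}$, where $\nabla$ is replaced by $(ik,\p_z)$. The linearization of \eqref{pert} on the mode $e^{\lambda t+ik\cdot x}$ is the map $\cL(\lambda,k)(v,\eta)=(F,h)\in V^*\times\C$ given by
\begin{equation}\label{lin}
\begin{split}
F(\varphi)&=\int_0^1\big[(\lambda+ik_1(U-\gamma))v+U'v_3e_1\big]\cdot\bar\varphi+a_k(v,\varphi)+\eta\big[(g+\sigma\abs k^2)\bar\varphi_3(1)-\gamma\bar\varphi_1(1)\big],\\
h&=(\lambda-i\gamma k_1/2)\eta-v_3(1).
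\end{split}
\end{equation}
Once $v_3$ and $\bar\varphi_3$ are written out, this is a polynomial in $(\lambda,k)$. We call $\lambda$ an eigenvalue at $k$ if $\cL(\lambda,k)$ has a kernel. For small $k$ there is exactly one small eigenvalue (Lemma \ref{long}), and it has the form
\begin{equation}\label{disp}
\lambda_*(k)=\delta k_1^2-\frac g3k_2^2+i\,d\,k_1^3-\nu k_1^4+O(\abs{k_1}^5+\abs kk_2^2).
\end{equation}
This defines the real coefficients $d$ and $\nu$. A \emph{threshold point} is a triple $(\gamma,g,\sigma)\in(0,\infty)^3$ with $\delta=0$. We call it \emph{admissible} if at this point
\begin{enumerate}
\item[(H1)] there is no eigenvalue with $\re\lambda\ge0$ at any $k\in\R^2\setminus\{0\}$;
\item[(H2)] $\nu>0$ and $9gd<4\gamma\nu$.
\end{enumerate}
Condition (H1) says that long waves are the first to become unstable. Numerical work indicates that this fails only at extremely small angles \cite{FDK}.

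\subsection{Statement of main results}

\begin{thm}\label{main}
Fix an admissible threshold point. There exist a neighborhood $\cU$ of this point and constants $c_0,C>0$ with the following property. Let $(\gamma,g,\sigma)\in\cU$ with $\delta>0$, and let $L_1,L_2\ge1$ satisfy
\begin{equation}\label{periods}
L_1\le c_0\delta^{-1},\qquad L_2\le\delta^{-1-1/50},\qquad L_1^2L_2\le\delta^{-2-1/50}.
\end{equation}
Suppose that $(u,p,\eta)$ solves \eqref{pert} for $0\le t\le1$, that $\int_\Sigma\eta=0$, and that in space-time Sobolev norms
\begin{equation}\label{data}
\norm u_{H^7(\{0<t<1,\ (x,y)\in\Omega(t)\})}+\norm\eta_{H^8((0,1)\times\Sigma)}\le\delta^2 .
\end{equation}
Then $(u,p,\eta)$ extends to a strong solution for all $t\ge0$, and for all $t\ge 0$
\begin{gather}
\frac1{L_1L_2}\Big(\norm{u(t)}_{H^1(\Omega(t))}^2+\norm{\eta(t)}_{H^4(\Sigma)}^2\Big)\le C\delta^2,\qquad\norm{\eta(t)}_{C^4}\le C\delta^{1/5},\label{res1}\\
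\frac{\delta^2}{L_1L_2}\int_t^{t+\delta^{-2}}\!\!\int_\Sigma\big(\eta^4+\abs{\p_1^2\eta}^2+\abs{\p_2\eta}^2\big)\le C\delta^4.\label{res2}
\end{gather}
\end{thm}

The second theorem makes the first unconditional in a large range of parameters. It covers every angle in $[12^\circ,90^\circ)$.

\begin{thm}\label{verify}
Let $5/24<\tan\theta<\infty$, $\gamma=\frac52\cot\theta$ and $g=\gamma\cot\theta$. There exists $\sigma_0(\theta)$ such that $(\gamma,g,\sigma)$ is an admissible threshold point for every $\sigma\ge\sigma_0(\theta)$.
\end{thm}

\begin{remark}
We impose smallness on a unit time interval so that compatibility conditions need not be listed. By the local theory (see \cite[Section 2.2]{Tice} and \cite{Be84,NTW}), \eqref{data} holds for all compatible initial data that are small enough in a high Sobolev norm. The extension is unique among solutions that are small in the space $X_{ul}$ of Section \ref{sec_red}.
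\end{remark}

\begin{remark}
By \eqref{disp}, all modes with $\delta/4\nu\le k_1^2\le\delta/2\nu$ and $\abs{k_2}\le c\delta$ are unstable. When $\delta^{1/2}L_1$ is large there are at least $c\,\delta^{1/2}L_1(1+\delta L_2)$ of them. For two-dimensional flows we may take $L_2=1$ and $L_1=c_0/\delta$, which gives order $\delta^{-1/2}$ unstable modes. The range \eqref{periods} also contains square cells of side $\delta^{-2/3}$, and cells in which $\delta^{1/2}L_1$ and $\delta L_2$ both tend to infinity, so that arbitrarily many oblique modes are unstable.
\end{remark}

\begin{remark}
The scale $\delta$ in \eqref{res1} is the one predicted by \eqref{model} below. We do not prove a matching lower bound, and we do not know the largest range of periods for which the theorem holds. Some condition like (H2) is to be expected: a formal computation shows that Korteweg--de Vries solitons of amplitude much larger than $\delta$ gain energy in \eqref{model} when $6gd>5\gamma\nu$.
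\end{remark}

\subsection{Discussion and plan of paper}

\textbf{The model equation.} Near the threshold one expects $\eta\sim\delta$, $\p_1\sim\delta^{1/2}$ and $\p_2\sim\delta$. With subscripts denoting derivatives, the surface should then follow
\begin{equation}\label{model}
\eta_t+\p_1\big(\gamma\eta^2+d\eta_{11}\big)+\p_1\big(\delta\eta_1+\nu\eta_{111}+g\eta\eta_1\big)=\tfrac g3\eta_{22}.
\end{equation}
The first bracket is conservative and acts on the time scale $\delta^{-3/2}$. Growth and damping act only on the longer scale $\delta^{-2}$. The energy identity by itself gives no bound. The conservative terms drop out of it, and the term $g\eta\eta_1$ adds a cubic source, because a thicker film is more unstable.

\textbf{The corrected energy.} Suppose for simplicity that $\eta$ does not depend on $x_2$, and let $\psi$ be its primitive with zero mean. Along \eqref{model}, as long as $\psi$ is small,
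\begin{equation}\label{heur}
\frac{d}{dt}\int\frac{(1-\mu\psi)\eta^2}2+\int\Big[\nu\eta_{11}^2+\Big(\frac g2+\frac{3\mu d}4\Big)\eta^2\eta_{11}+\frac{\mu\gamma}6\eta^4\Big]\le\delta\int\eta_1^2+\text{small terms}.
\end{equation}
Condition (H2) says exactly that the bracket is a positive definite form in $(\eta^2,\eta_{11})$ for some $\mu>0$. The quartic term then dominates the source as soon as the amplitude exceeds $C\delta$.

The idea of gaining $\int\eta^4$ by testing the energy law against a primitive comes from Tartar's compensated compactness argument for Burgers' equation \cite{Tar}. Estimates of this type were used for the Kuramoto--Sivashinsky equation by Giacomelli--Otto \cite{GO} and Goldman--Josien--Otto \cite{GJO}, and a corrected energy for that equation appears in the recent work of Ingimarson--Kukavica--Xu \cite{IKX}. A related monotonicity formula for the Korteweg--de Vries equation is due to Tao \cite{Tao}. What matters here is that with a weight $\mu$ of order one the dispersive term is absorbed, even though dispersion is much stronger than dissipation.

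\textbf{Passing to Navier--Stokes.} We do not approximate solutions of \eqref{pert} by solutions of \eqref{model}. Instead we show that $\eta$ solves \eqref{model} up to remainders that are small compared with the dissipation in \eqref{heur}, for all time and uniformly in the periods.

Section \ref{sec_lin} treats the linearized problem and proves Theorem \ref{verify}. Section \ref{sec_red} reduces \eqref{pert} to a scalar equation. Section \ref{sec_non} estimates the remainders, and Section \ref{sec_ap} proves the a priori estimate and Theorem \ref{main}.

\section{The linearized problem}\label{sec_lin}

We write $\xi=ik$, and in this section $\norm\cdot$ is the norm of $L^2(0,1)$. Put
\[
\abs v_{\lambda,k}^2=(1+\abs\lambda+\abs k^2)\norm v^2+\norm{v'}^2 .
\]
We use Korn's inequality in a slab \cite{Be81} and the trace inequality, in the forms
\[
a_k(v,v)\gs\abs v_{0,k}^2,\qquad \abs{v(1)}\ls\br k^{-1/2}\abs v_{0,k},
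\]
both uniform in $k\in\R^2$. We give $(v,\eta)$ and $(F,h)$ the norms
\begin{equation}\label{norms}
\abs v_{\lambda,k}+\br k^{1/2}(1+\abs\lambda+\abs k)\abs\eta\qquad\text{and}\qquad\abs F^*_{\lambda,k}+\br k^{1/2}\abs h ,
\end{equation}
where the star denotes the dual norm. In these norms $\cL(\lambda,k)$ is uniformly bounded.

\subsection{Long waves}

At $(\lambda,k)=0$ and $\eta=0$ the form in \eqref{lin} is $\int v_h'\cdot\bar\varphi_h'$, which is coercive. So for small $(\lambda,k)$ the equation $F=0$ with $\eta=1$ determines $v$ holomorphically. Let $\cP(\lambda,k)$ be the resulting value of $h$. The small eigenvalues are the zeros of $\cP$.

\begin{lem}\label{long}
Near the origin $\cP=\mathfrak u(\lambda,k)(\lambda-\lambda_*(k))$, where $\mathfrak u$ and $\lambda_*$ are analytic, $\mathfrak u(0,0)=1$, and \eqref{disp} holds. The function $\re\lambda_*$ is even in $k_1$ and in $k_2$. Moreover,
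\begin{equation}\label{sigma}
\cP=\cP|_{\sigma=0}+\sigma\abs k^4\big(\tfrac13+O(\abs\lambda+\abs k)\big),
\end{equation}
with an error term independent of $\sigma$. In particular $d$ and $\nu-\sigma/3$ do not depend on $\sigma$.
\end{lem}

\begin{proof}
To leading order $v_h=\gamma ze_1$, the pressure equals $g$, and $v_3=-\gamma\xi_1z^2/2$. The first order correction $\dot v_h$ satisfies
\[
\dot v_h''=g\xi+\big[\gamma\lambda z-\gamma^2\xi_1(z-z^2/2)\big]e_1,\qquad\dot v_h(0)=\dot v_h'(1)=0 .
\]
Since $\int_0^1\dot v_h=-\int_0^1(z-z^2/2)\dot v_h''$ and $-v_3(1)=\xi\cdot\int_0^1 v_h$, we find
\[
\cP=\lambda+\delta\xi_1^2-\tfrac g3\xi_2^2-\tfrac{5\gamma}{24}\lambda\xi_1+O((\abs\lambda+\abs k)^3).
\]
The factorization follows from the implicit function theorem. The equations are real and invariant under reflection in $x_2$. Hence $\lambda_*(-k)=\overline{\lambda_*(k)}$ and $\lambda_*$ is even in $k_2$, which gives \eqref{disp} and the evenness of $\re\lambda_*$. Finally, $\sigma$ enters linearly, through the source $\sigma\abs k^2\xi\cdot\int\bar\varphi_h$. This source changes $\int v_h$ by $-\sigma\abs k^2(\xi/3+O(\abs k(\abs\lambda+\abs k)))$, which gives \eqref{sigma}.
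\end{proof}

\subsection{Resolvent estimates}

Fix a real function $B\in C_c^\infty((1,2)\times\R^2)$, even in $x_2$, with integral one. Let $\hat B(\lambda,k)=\int Be^{-\lambda t-ik\cdot x}\,dt\,dx$. We damp the long waves artificially by setting
\[
\cL_\kappa(v,\eta)=\cL(v,\eta)+(0,\kappa\hat B\eta).
\]
When $\cL_\kappa$ is invertible, $\cG_\kappa(\lambda,k)$ denotes the $\eta$ component of $\cL_\kappa^{-1}(0,1)$.

\begin{prop}\label{resolvent}
Fix an admissible threshold point. There exist $\kappa_0,\alpha,C_0>0$ such that the following hold for all parameters near this point.
\begin{enumerate}
\item $\cL_{\kappa_0}(\lambda,k)$ has a uniformly bounded inverse for $\re\lambda\ge-\alpha$ and $\abs{\im k}\le\alpha$.
\item If $\delta>0$, $C_0\delta^2\le\kappa\le\kappa_0$, $\re\lambda\ge-\delta^2$ and $k\in\R^2$, then $\cL_\kappa(\lambda,k)$ is invertible, $\abs{\cG_\kappa}\ls\kappa^{-1}$, and $(\abs\lambda+\abs k)\abs{\cG_\kappa}\ls\kappa^{-3/4}$.
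\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1 -- High frequencies.} Let $\re\lambda\ge0$, $k\in\R^2$ and $\kappa=0$. Put $\ell=\lambda-i\gamma k_1/2$ and $b(v,\varphi)=\ell\int v\cdot\bar\varphi+a_k(v,\varphi)$, so that $\abs{b(v,v)}\gs\abs v_{\lambda,k}^2$. Consider the principal part
\[
b(v,\varphi)+\sigma\abs k^2\eta\bar\varphi_3(1)=F(\varphi),\qquad\ell\eta-v_3(1)=h .
\]
Define $v^F$ and $\chi$ by $b(v^F,\cdot)=F$ and $b(\chi,\varphi)=\bar\varphi_3(1)$, and set $n=\chi_3(1)$. Then
\[
v=v^F-\sigma\abs k^2\eta\chi,\qquad(\ell+\sigma\abs k^2n)\eta=h+v_3^F(1),
\]
with $\abs\chi_{\lambda,k}\ls\br k^{-1/2}$ and $\abs n\ls\br k^{-1}$.

We claim that $\abs{\ell+\sigma\abs k^2n}\gs\abs\lambda+\abs k$ when $\abs\lambda+\abs k$ is large. This is clear if $\abs\ell\ge C\br k$ for a large $C$. Otherwise $\abs k\ge1$ and $\abs\ell\ls\abs k$. A field supported in $1-z\le1/\abs k$ can be chosen with $\varphi_3(1)=1$ and $\abs\varphi_{\lambda,k}^2\ls\abs k$. Testing with it gives $\abs\chi^2_{\lambda,k}\gs\abs k^{-1}$. Hence $\re n=\re b(\chi,\chi)\ge a_k(\chi,\chi)\gs\abs k^{-1}$, and the claim follows.

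The principal part therefore has a uniformly bounded inverse. The other terms in \eqref{lin} have operator norm $O((\abs\lambda+\abs k)^{-1/2})$, so the same is true of $\cL$.

\emph{Step 2 -- Intermediate frequencies.} The operator $\cL$ is a compact perturbation of an isomorphism. At the threshold point it is injective when $\re\lambda\ge0$ and $(\lambda,k)\ne0$. For $k\neq0$ this is (H1), and for $k=0$ we get first $\eta=0$ and then $v=0$. By compactness and Step 1, for each $r>0$ the inverse is uniformly bounded on $\{\re\lambda\ge0,\ \abs\lambda+\abs k\ge r/2\}$.

Small changes of $\kappa$, $\re\lambda$, $\im k$ and the physical parameters change $\cL_\kappa$ by a uniformly small operator in the norms \eqref{norms}. For $\im k$, note that a shift of $k$ by $k'$ changes $v_3$ by $-ik'\cdot\int_0^zv_h$, whose norm is $O(\abs{k'}\abs v_{\lambda,k})$. This proves both items for $\abs\lambda+\abs k\ge r$, once $\kappa_0$ and $\alpha$ are small.

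\emph{Step 3 -- Low frequencies.} Choose $r$ so that for $\abs\lambda+\abs k\le r$ and real $k$ we have $\re(\hat B/\mathfrak u)\ge1/2$ and
\[
\re\lambda_*(k)\le C\delta^2-c(k_1^4+k_2^2).
\]
This is possible by Lemma \ref{long}, since $\nu>0$. Eliminating $v$ reduces $\cL_\kappa$ to the scalar $\cP+\kappa\hat B=\mathfrak u\cdot(\lambda-\lambda_*+\kappa\hat B/\mathfrak u)$. Looking at the real part of the second factor gives, under the assumptions of the second item,
\[
\abs{\cG_\kappa}^{-1}=\abs{\cP+\kappa\hat B}\gs\kappa+k_1^4+k_2^2+\abs{\lambda-\lambda_*}\gs\kappa^{3/4}(\abs\lambda+\abs k).
\]
This proves the second item. For the first, take $\kappa=\kappa_0$ and perturb as in Step 2, decreasing $\alpha$ and the neighborhood.
\end{proof}

\subsection{Verification of the hypotheses}

\begin{proof}[Proof of Theorem \ref{verify}]
Here $\delta=0$ and $\gamma<12$. Constants in this proof depend only on $\gamma$. By Lemma \ref{long}, (H2) holds for large $\sigma$.

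To prove (H1) we first show that
\begin{equation}\label{twelve}
I:=\int_0^1(1-z)\abs{v_3}\abs{v_1}\le\tfrac1{12}a_k(v,v).
\end{equation}
Let $v_\perp$ be the component of $v_h$ orthogonal to $k\neq0$. Put $P=\norm{v_3'}$, $Y=\abs k\norm{v_\perp}$ and $T=\norm{v_h'+ikv_3}$. Incompressibility gives $a_k(v,v)=4P^2+Y^2+T^2$ and $\abs k^2\norm{v_h}^2=P^2+Y^2$. Also $\abs{v_3}\le z^{1/2}P$. If $\abs k\ge1$, then
\[
I\le12^{-1/2}P(P^2+Y^2)^{1/2}\le\tfrac1{12}(4P^2+Y^2).
\]
If $\abs k\le1$, then $I\le\frac16P\norm{v_h'}\le\frac16P(T+P)\le\frac1{12}(4P^2+T^2)$. This proves \eqref{twelve}.

Suppose that $(v,\eta)\ne0$ is in the kernel of $\cL(\lambda,k)$, with $\re\lambda\ge0$ and $k\ne0$. Take $\varphi=v$, use $h=0$, and take real parts:
\[
\re\lambda\,\big(\norm v^2+(g+\sigma\abs k^2)\abs\eta^2\big)+a_k(v,v)\le\gamma I+\gamma\abs\eta\abs{v_1(1)} .
\]
Since $\gamma<12$, this gives $\abs v_{0,k}\ls\abs\eta$, and we may take $\eta=1$. The equation $h=0$ then gives $\abs\lambda\ls\abs k$. Testing with $\varphi=(2izk/\abs k^2,z^2)$ gives $\sigma\abs k^2\ls\abs k+\abs k^{-1}$. For large $\sigma$ it follows that $\abs\lambda+\abs k\ls\sigma^{-1/3}$, so $\cP(\lambda,k)=0$.

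Now factor $\cP|_{\sigma=0}$ as in Lemma \ref{long}. Because $\delta=0$, its root has real part at most $C\abs k^4$. Then \eqref{sigma} yields $\re\lambda\le(C-\sigma/4)\abs k^4<0$ for large $\sigma$, a contradiction.
\end{proof}

\section{Reduction to an equation for the free surface}\label{sec_red}

From now on we fix an admissible threshold point. We regard periodic functions as functions of $\omega=(t,x)\in\R^3$, so that no constant depends on the periods. The symbol $\p^\beta$ denotes a derivative in $(t,x)$.

\subsection{Function spaces}

Let $X$ be the space of $W=(v_h,\eta)$ on $\R^3$ such that the first norm in \eqref{norms} of $\hat W(\tau,k)$, taken at $\lambda=i\tau$, is square integrable against $(1+\tau^2+\abs k^2)^6\,d\tau\,dk$. Define $Y$ in the same way from the second norm. The norms \eqref{norms} at two frequencies are comparable up to a polynomial in their difference, so smooth cutoffs act boundedly on $X$ and $Y$.

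Let $\chi_\omega$ be the translates of a fixed cutoff equal to one on the unit ball. We set
\[
\norm W_{X_{ul}}=\sup_\omega\norm{\chi_\omega W}_X,\qquad\text{and, for periodic $W$,}\qquad\norm W_{X_{per}}^2=\int_{\R\times\Sigma}\norm{\chi_\omega W}_X^2\,d\omega ,
\]
and likewise for $Y$. Since $H^6(\R^3)\subset C^4_b$, the $X_{ul}$ norm controls four $(t,x)$ derivatives of $\eta$, and of $v$ as an $H^1(0,1)$-valued function.

\begin{lem}\label{nonlin}
Equation \eqref{weak} and the kinematic condition have the form $\cL W=\cN(W)$. The map $\cN:X\to Y$ is analytic near $0$, with $\cN(0)=0$ and $\cN'(0)=0$. It is local in $t$ and has finite range in $x$. In particular it is also analytic from a ball of $X_{ul}$ to $Y_{ul}$.
\end{lem}

\begin{proof}
Let $\bB^s=L^2((0,1);H^s(\R^3))$, and let $\bA$ consist of the $f\in\bB^6$ with $\nabla_{x,z}f\in\bB^6$. Then $\bA\subset L^\infty((0,1);H^6)$. So $\bA$ is an algebra, and its elements multiply $\bB^s$ for $0\le s\le6$.

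If $W\in X$, then $v\in\bA$ and $\dt v\in\bB^{11/2}$. At wave vector $k$, the $L^2(0,1)$ norm of $\nabla_{x,z}^j\check\eta$ is at most $C\br k^{j-1/2}\abs{\hat\eta}$ for $j\le2$. Hence $\check\eta$, $\nabla_{x,z}\check\eta$ and $\dt\check\eta$ lie in $\bA$. For small $W$ it follows that $\mathcal A-I$ and $u\circ\Phi$ lie in $\bA$, and that $\dt\mathcal A$ and $\nabla\mathcal A$ lie in $\bB^6$.

After the change of variables, each bulk term in \eqref{weak} is therefore of one of three types:
\begin{enumerate}[(a)]
\item $\int f\cdot\varphi$ with $f\in\bB^{11/2}$;
\item $\int f:\nabla\varphi$ with $f\in\bB^6$;
\item $\int f_1f_2\varphi_j$ with $f_1,f_2\in\bB^6$, which arises when $\nabla\mathcal A$ multiplies the test function.
\end{enumerate}
The first two types belong to $Y$. The third equals $\int(\int_z^1f_1f_2)\p_z\varphi_j$, which is of the second type.

Traces of elements of $\bA$ lie in $\br{D_x}^{-1/2}H^6$. The boundary terms in \eqref{weak} pair $\varphi(1)$ with such traces or with their first $x$ derivatives, so they belong to $Y$. The kinematic nonlinearity $\gamma\eta^2\p_1\eta/2$ is itself such a trace. All these expressions are convergent power series in $W$, and their linear part is \eqref{lin}. The locality is evident.
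\end{proof}

\subsection{The damped problem}

Given an input $w\in L^\infty(\R^3)$ and a force $F\in Y_{ul}$, consider
\begin{equation}\label{damped}
\cL W+\big(0,\kappa_0B*(\eta-w)\big)=\cN(W)+F .
\end{equation}
When $w=\eta$ the artificial term vanishes. Below, $\cK$ denotes convolution with a nonnegative measure that is supported in $\{t\ge0\}$ and has a finite exponential moment. The measure may change from line to line.

\begin{prop}\label{solmap}
There is $r_0>0$ such that for $\norm w_{L^\infty}+\norm F_{Y_{ul}}<r_0$, the problem \eqref{damped} has a unique small solution $W(w;F)\in X_{ul}$. It is analytic in $(w,F)$ and commutes with translations and with reflection in $x_2$. Its values for $t<T$ depend only on $F$ for $t<T$ and on $w$ for $t<T-1$.

Write $E(w;F)$ and $Q(w;F)$ for its surface function and its flux, and omit $F$ when $F=0$. For $1\le j\le3$ and $\abs\beta\le4$ we have the pointwise bounds
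\begin{equation}\label{kernel}
\big|\p^\beta E^{(j)}(w)[f_1,\dots,f_j]\big|+\big|\p^\beta Q^{(j)}(w)[f_1,\dots,f_j]\big|\ls\prod_{i=1}^j\cK\abs{f_i},
\end{equation}
where $\cK$ has a bounded, exponentially decaying density. The same bounds hold for the velocity, measured in $H^1(0,1)$. If $w$ and $F$ are periodic, then
\begin{equation}\label{force}
\norm{W(w;F)-W(w;0)}_{X_{per}}\ls\norm F_{Y_{per}}.
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{resolvent} and Plancherel's theorem, $\cL_{\kappa_0}^{-1}:Y\to X$ is bounded. It stays bounded after conjugation by $e^{a\cdot\omega}$ for $\abs a\le\alpha$, so
\[
\norm{\chi_\omega\cL_{\kappa_0}^{-1}\chi_{\omega'}}_{Y\to X}\ls e^{-\alpha\abs{\omega-\omega'}} .
\]
It is causal by the Paley--Wiener theorem. Hence it is bounded from $Y_{ul}$ to $X_{ul}$. It is also bounded in the weighted norms $\sup_\omega e^{-a\abs{\omega-\omega_0}}\norm{\chi_\omega\,\cdot\,}$ for $0\le a\le\alpha/2$, uniformly in $\omega_0$.

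The contraction principle and Lemma \ref{nonlin} give existence, uniqueness and analyticity. Each iterate has the stated symmetries and causality, so the limit has them too.

Since $\cN$ has finite range, a Neumann series shows that $\cL_{\kappa_0}-\cN'(W)$ is invertible in the weighted norms. The derivative $W'(w)f$ solves this linear equation with source $(0,\kappa_0B*f)$. So its norm with $a=\alpha/6$ is bounded by $C\int e^{-\alpha\abs{\omega-\omega_0}/6}\abs f$. For $j=2,3$ the source is a sum of local multilinear expressions in lower derivatives, and we use the weight with $a=j\alpha/6$. Now evaluate at $\omega_0$ by the Sobolev embedding, and use causality to discard the future values of the $f_i$. This gives \eqref{kernel}.

Applied to the difference of two solutions, the same argument bounds $\norm{\chi_\omega(W(w;F)-W(w;0))}_X$ by $C\int e^{-\alpha\abs{\omega-\omega'}/2}\norm{\chi_{\omega'}F}_Y\,d\omega'$. Young's inequality gives \eqref{force}.
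\end{proof}

For a constant $c$, the operator $Q'(c)$ is a convolution. By \eqref{kernel} its kernel is causal and decays exponentially, as do its first two $c$ derivatives. Let $m_c=(m_c^1,m_c^2)$ be its symbol and put $m=m_0$. We write $\mathsf O$ for any uniformly bounded symbol on $\{\re\lambda>-\alpha',\ k\in\R^2\}$ that is holomorphic in $\lambda$, where $\alpha'>0$ is small and fixed.

\begin{lem}\label{coef}
For small constants $c$ we have $Q(c)=\gamma(c^2+c^3/3)e_1$. Moreover,
\begin{equation}\label{taylor}
\begin{split}
m^1&=\delta\xi_1+d_0\xi_1^2+\nu_0\xi_1^3+\lambda\tau(\lambda,k)+\xi_1^4\mathsf O+\xi_2^2\mathsf O,\\
m^2&=\xi_2\big(-g/3+\lambda\mathsf O+\xi_1\mathsf O+\xi_2\mathsf O\big),
\end{split}
\end{equation}
where $\tau$ is of type $\mathsf O$ and $\tau=\tau_0+\lambda\mathsf O+\xi_1\mathsf O+\xi_2\mathsf O$. If $\beta_0$ is the coefficient of $c\xi_1$ in the Taylor series of $m_c^1$, then
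\begin{equation}\label{ident}
d_0=d+O(\delta),\qquad\nu_1:=\nu_0-\tau_0d_0=\nu+O(\delta),\qquad\beta_1:=\beta_0-2\gamma\tau_0=g+O(\delta).
\end{equation}
\end{lem}

\begin{proof}
The Nusselt flow of depth $1+c$ corresponds to $u=\gamma cye_1$, $p=gc$ and $\eta=c$. It solves \eqref{damped} with $w=c$, which gives $Q(c)$. In particular $m^1_c(0,0)=2\gamma c+\gamma c^2$.

The symbol $m$ is bounded and holomorphic in a tube around $\{\re\lambda\ge0,\ k\in\R^2\}$. By symmetry $m^1$ is even in $k_2$ and $m^2$ is odd. Taylor's theorem, applied one variable at a time, gives the form \eqref{taylor}. It remains to identify the coefficients.

A long-wave eigenmode of the film of depth $1+c$ solves the linearization of \eqref{damped} at $w=c$, with input equal to its own surface function. By uniqueness in the weighted spaces and the kinematic condition, its eigenvalue satisfies
\begin{equation}\label{shell}
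\lambda+\xi\cdot m_c(\lambda,k)=0 .
\end{equation}
For $c=0$, comparison with \eqref{disp} identifies the coefficients $\delta$ and $-g/3$ and gives the first two relations in \eqref{ident}.

For general $c$ and $k_2=0$, rescaling the depth to one in \eqref{disp} shows that the eigenvalue is
\[
-(2\gamma c+\gamma c^2)\xi_1-\Big(\frac{2\gamma^2}{15}(1+c)^6-\frac g3(1+c)^3\Big)\xi_1^2+O(\abs{\xi_1}^3).
\]
Insert this in \eqref{shell} and compare the coefficients of $c\xi_1^2$. The result is $\beta_0-2\gamma\tau_0=4\gamma^2/5-g=g+6\delta$.
\end{proof}

\subsection{The initial value problem}\label{sec_ivp}

Take the solution in Theorem \ref{main}. Multiply its flattened form by a smooth function of $t$ that equals $0$ for $t\le1/4$ and $1$ for $t\ge1/2$. The product solves $\cL W=\cN(W)+F$ for $t<1$. The force $F$ is supported in $1/4\le t\le1/2$, satisfies $\norm F_{Y_{per}}\ls\delta^2$ by \eqref{data}, and its kinematic component has zero mean on $\Sigma$.

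Extend the product beyond $t=1$ as a small element of $X_{per}$. Uniqueness and causality in Proposition \ref{solmap} show that its surface function $w$ satisfies
\begin{equation}\label{fixed}
w=E(w;F)
\end{equation}
for $t\le1$.

If \eqref{fixed} holds for $t\le T$ and $w$ is small, then the right side is already determined for $t\le T+1$, because of the delay in $B$. Thus \eqref{fixed} extends $w$ uniquely by one unit of time. As long as $w$ stays small in $L^\infty$, the function $W(w;F)$ solves \eqref{weak} and the kinematic condition for $t>1/2$, with $\eta=w$.

At each time, $u$ is then a weak solution of a Stokes problem with $L^2$ force, $H^{1/2}$ boundary stress and $C^4$ boundary. Standard elliptic regularity (see \cite{Be81}) gives $u\in H^2$ and a pressure $p\in H^1$, so the solution is strong. It therefore suffices to bound $w$.

By \eqref{force}, on any interval $(-\infty,T]$ on which $w$ is defined and small,
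\begin{equation}\label{scalar}
w=E(w)+e,\qquad\dt w+\diverge Q(w)=f_1,\qquad\norm e_{H^4}+\norm{f_1}_{H^1}\ls\delta^2 .
\end{equation}
The norms are taken on $(-\infty,T)\times\Sigma$. All these functions vanish for $t\le0$, and $\int_\Sigma w=0$.

\section{Estimates of the nonlinearities}\label{sec_non}

Subscripts on $w$ now denote derivatives. Throughout this section $w$ satisfies \eqref{scalar} for $t\le T$, and
\begin{equation}\label{sup}
\abs{\p^\beta w}\le M:=\delta^{1/5}\quad\text{for }\abs\beta\le2 .
\end{equation}
We put $\ep=M^{1/4}=\delta^{1/20}$ and define
\[
\br f=\int_{-\infty}^T\int_\Sigma e^{2\delta^2(t-T)}f\,dx\,dt,\qquad\norm f_q=\br{\abs f^q}^{1/q},\qquad\norm f=\norm f_2 .
\]
The dissipation functional is
\begin{equation}\label{N}
N^2=N(T)^2=\norm{w^2}^2+\norm{w_{11}}^2+\norm{w_2}^2+\delta^2\norm w^2+\delta^2 .
\end{equation}
We call $f$ \emph{negligible} if $\norm f\ls\ep N$.

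For small $\delta$ the operators $\cK$ are bounded in each norm $\norm\cdot_q$. A multiplier that is bounded and holomorphic in $\re\lambda>-\delta^2$ is causal, so it is bounded in $\norm\cdot$ by its supremum. This applies to the symbols $\mathsf O$.

Integration by parts in $x_1$ gives
\begin{gather*}
\br{w_1^4}=-3\br{ww_1^2w_{11}},\qquad\br{\abs{w_1}^3}=-2\br{w\abs{w_1}w_{11}},\\
\br{\abs ww_1^2}=-\tfrac12\br{w\abs ww_{11}},\qquad\br{w_1^2}=-\br{ww_{11}}.
\end{gather*}
Consequently
\begin{equation}\label{interp}
\begin{gathered}
\norm{w_1}_4^2\ls MN,\qquad\norm w_4\norm{w_1}_4\ls M^{1/2}N,\qquad\norm{w_1}_3^3\ls M^{1/2}N^2,\\
\br{\abs ww_1^2}\le N^2,\qquad\delta\norm{w_1}\le\delta^{1/2}N .
\end{gathered}
\end{equation}

\subsection{Extra derivatives are small}

\begin{lem}\label{gain}
The following are negligible: $\p^\beta w_{11}$ and $\p^\beta w_2$ for $1\le\abs\beta\le2$, the function $w_t$, and all first derivatives of $Q(w)$.
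\end{lem}

\begin{proof}
The symbol of $E'(0)$ is $E_0=\kappa_0\hat B\cG_{\kappa_0}$. Put $\kappa=M\kappa_0/(1+M)$ and $K=\kappa_0\hat B\cG_\kappa/(1+M)$. The resolvent identity $\cG_\kappa-\cG_{\kappa_0}=(\kappa_0-\kappa)\hat B\cG_\kappa\cG_{\kappa_0}$ says that $K(1+M-E_0)=E_0$.

Let $\mathcal R=w-E_0w=E(w)-E'(0)w+e$. Then $(1+M-E_0)w=Mw+\mathcal R$, and hence
\begin{equation}\label{rep}
w=\mathcal R+K(Mw+\mathcal R).
\end{equation}
By Proposition \ref{resolvent} and the rapid decay of $\hat B$, the operator $\p^\beta K$ has norm $O(M^{-3/4})$ for $1\le\abs\beta\le2$. Translation invariance gives
\begin{align*}
\p_1^2\mathcal R&=(E'(w)-E'(0))w_{11}+E''(w)[w_1,w_1]+\p_1^2e,\\
\p_2\mathcal R&=(E'(w)-E'(0))w_2+\p_2e .
\end{align*}
By \eqref{kernel} and \eqref{interp}, these functions and their derivatives of order at most two have norm $O(MN)$. Here we used $\delta^2\le\delta N$. Apply $\p^\beta\p_1^2$ or $\p^\beta\p_2$ to \eqref{rep}. The result has norm $O(MN+M^{-3/4}MN)=O(\ep N)$, which proves the first claim.

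For $j=1,2$ we have $\p_jQ(w)=mw_j+(Q'(w)-Q'(0))w_j$. The second term is bounded by $C\,\cK\abs w\,\cK\abs{w_j}$, so it is negligible by \eqref{interp}. Since $m=\delta\xi_1e_1+\xi_1^2\mathsf O+\xi_2\mathsf O+\lambda\mathsf O$, the first claim gives
\[
\norm{\p_jQ(w)}\ls\ep N+\norm{w_{1t}}\ls\ep N+\norm{w_t}^{1/2}\norm{w_{11t}}^{1/2}\ls\ep N+(\ep N\norm{w_t})^{1/2}.
\]
The conservation law in \eqref{scalar} now shows that $w_t$ is negligible, and then so is $\p_jQ(w)$. Finally, $\abs{\dt Q(w)}\ls\cK\abs{w_t}$.
\end{proof}

\subsection{The equation for the surface}

\begin{prop}\label{equation}
The function $w$ satisfies
\begin{equation}\label{eq}
\begin{gathered}
w_t+\p_1\big(\gamma w^2+d_0w_{11}+G\big)=\p_2\Pi+f,\\
G=\delta w_1+\nu_1w_{111}+\beta_1ww_1+\p_1\rho_1+\rho_3,\qquad\Pi=\tfrac g3w_2+\rho_2 .
\end{gathered}
\end{equation}
Here $G$, $\rho_1$ and $\rho_2$ are negligible, $\br{\abs{w_1\rho_3}}\ls\ep N^2$, and $\norm f_{L^2((-\infty,T)\times\Sigma)}\ls\delta^2$. The functions $\rho_i$ and $f$ do not depend on $T$.
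\end{prop}

\begin{proof}
\emph{Step 1 -- The nonlinear part of the flux.} Fix a point $\omega$ and expand $Q$ about the constant $c=w(\omega)$. By \eqref{kernel}, at this point
\[
Q(w)=Q(c)+Q'(c)(w-c)+O\big((\cK\abs{w-c})^2\big).
\]
Put $Z=\abs{w_{11}}+\abs{w_2}+\abs{w_t}$, so that $\norm Z\ls N$ and $Z\ls M$. Integrating along segments gives $\cK\abs{w-c}\ls\cK\abs{w_1}+\cK Z$ at $\omega$.

Next expand $m_c=m+c\dot m+O(c^2)$ at the level of kernels. Since $m(0,0)=0$, we have $m(w-c)=mw$. Taylor's formula, to second order in $x_1$ and to first order in $t$ and $x_2$, gives $\dot m^1(w-c)=\beta_0w_1+O(\cK Z)$ at $\omega$. With Lemma \ref{coef} we obtain
\[
Q^1(w)=m^1w+\gamma w^2+\beta_0ww_1+\rho_3,\qquad Q^2(w)=m^2w+\rho_4,
\]
where
\[
\abs{\rho_3}\ls\abs w^3+\abs w\cK Z+(\cK Z)^2+(\cK\abs{w_1})^2,\qquad\abs{\rho_4}\ls\abs w\cK\abs{w_1}+(\cK\abs{w_1})^2+M\cK Z .
\]
By \eqref{interp} both remainders are negligible, and
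\[
\br{\abs{w_1\rho_3}}\ls\norm{ww_1}N+MN^2+\norm{w_1}_3^3\ls\ep N^2 .
\]

\emph{Step 2 -- The linear part.} By \eqref{taylor},
\begin{equation}\label{Q1}
Q^1=\gamma w^2+d_0w_{11}+\delta w_1+\nu_0w_{111}+\beta_0ww_1+\rho_3+\mathsf Ow_{1111}+\mathsf Ow_{22}+\tau w_t .
\end{equation}
Lemma \ref{gain} and \eqref{interp} show that $Q^1-\gamma w^2-d_0w_{11}$ and $Q^2+\frac g3w_2$ are negligible.

In the last term of \eqref{Q1} substitute $w_t=f_1-\p_1Q^1-\p_2Q^2$. Then insert \eqref{Q1} in the conservation law and move the terms containing $\p_2$ into the second component of the flux. This gives \eqref{eq} with
\begin{align*}
\rho_1&=\mathsf Ow_{111}-(\tau-\tau_0)Q^1-\tau_0(Q^1-\gamma w^2-d_0w_{11}),\\
\rho_2&=-(Q^2+\tfrac g3w_2)-\mathsf Ow_{12}+\tau\p_1Q^2,\qquad f=f_1-\tau\p_1f_1 .
\end{align*}
The function $(\tau-\tau_0)Q^1$ is a sum of bounded multipliers applied to first derivatives of $Q^1$. So $\rho_1$ and $\rho_2$ are negligible by Lemma \ref{gain}. So is
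\[
\p_1\rho_1=\mathsf Ow_{1111}-\tau\p_1Q^1+\tau_0(2\gamma ww_1+d_0w_{111}),
\]
and hence so is $G$. The bound on $f$ follows from \eqref{scalar}. Independence of $T$ follows from causality.
\end{proof}

\section{A priori estimates and global existence}\label{sec_ap}

Define the total energy
\[
\cE(t)=\norm{w(t)}_{L^2(\Sigma)}^2+N(t)^2 .
\]
In the next two subsections we assume \eqref{periods}, \eqref{scalar} and
\begin{equation}\label{boot}
\cE(t)\le\Lambda\delta^2L_1L_2\quad\text{for all }t\le T,
\end{equation}
where $\Lambda\ge1$. We take $\delta$ small depending on $\Lambda$, but the constants in $\ls$ do not depend on $\Lambda$.

By \eqref{periods}, $L_1L_2=(L_1^2L_2\cdot L_2)^{1/2}\le\delta^{-3/2-1/50}$. Since $L_1,L_2\ge1$, \eqref{kernel} and \eqref{force} give
\begin{equation}\label{supest}
\abs{\p^\beta w}\ls\sup_{t\le T}\norm{w(t)}_{L^2(\Sigma)}+\delta^2\ls\Lambda^{1/2}\delta^{6/25}\quad\text{for }\abs\beta\le4 .
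\end{equation}
Thus \eqref{sup} holds, and Section \ref{sec_non} applies with any final time up to $T$.

\subsection{Preliminaries}

A bar now denotes the average in $x_1$. We write $\p_1^{-1}f$ for the $x_1$-primitive of $f-\bar f$ with zero average. On each line $x_2=\text{const}$,
\begin{equation}\label{prim}
\norm{\p_1^{-1}f}_{L^\infty(dx_1)}\le L_1^{1/2}\norm f_{L^2(dx_1)} .
\end{equation}
Set
\[
A=L_1^{1/2}\sup_{t\le T,\ x_2}\norm{w(t,\cdot,x_2)}_{L^2(dx_1)} .
\]

\begin{lem}\label{small}
We have $A^2\ls\Lambda(c_0^2+\delta^{1/200})$ and $\norm{\bar w}_4^4\ls\Lambda\delta^{1/50}N^2$.
\end{lem}

\begin{proof}
By Lemma \ref{gain} with final time $t$,
\[
\norm{w_2(t)}_{L^2(\Sigma)}^2=2\br{w_2w_{2t}}+2\delta^2\norm{w_2}^2\ls\ep N(t)^2 .
\]
On each line,
\[
\int w^2\,dx_1\le L_2^{-1}\norm{w(t)}^2_{L^2(\Sigma)}+2\norm{w(t)}_{L^2(\Sigma)}\norm{w_2(t)}_{L^2(\Sigma)} .
\]
Hence $A^2\ls\Lambda(\delta^2L_1^2+\ep^{1/2}\delta^2L_1^2L_2)$, and the first bound follows from \eqref{periods}.

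Averaging \eqref{eq} in $x_1$ gives $\bar w_t=\frac g3\bar w_{22}+\p_2\bar\rho_2+\bar f$. Since $\bar w$ has zero mean in $x_2$, Poincar\'e's inequality gives
\[
\frac d{dt}\norm{\bar w}_{L^2(\Sigma)}^2+\frac c{L_2^2}\norm{\bar w}_{L^2(\Sigma)}^2\ls\norm{\rho_2}_{L^2(\Sigma)}^2+L_2^2\norm f_{L^2(\Sigma)}^2 .
\]
By Proposition \ref{equation} and \eqref{boot}, the integral of $\norm{\rho_2}^2_{L^2(\Sigma)}$ over any time interval of length $\delta^{-2}$ is $O(\ep^2\Lambda\delta^2L_1L_2)$. Summing over such intervals, we find
\[
\frac{L_2}{L_1}\sup_{t\le T}\norm{\bar w(t)}_{L^2(\Sigma)}^2\ls\Lambda(1+\delta^2L_2^2)\ep^2\delta^2L_2^2+\delta^4L_2^3\ls\Lambda\delta^{1/50}.
\]
Finally, $\norm{\bar w(t)}_{L^\infty}^2\le(L_2/L_1)\norm{w_2(t)}_{L^2(\Sigma)}^2$. Multiplying the last two bounds and integrating in time gives the second claim.
\end{proof}

\subsection{The corrected energy estimate}

At the threshold point there is $\mu>0$ with
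\[
\Big(\frac g2+\frac{3\mu d}4\Big)^2<\frac23\mu\gamma\nu .
\]
Indeed, by (H2) we may take $\mu=2g/(3\abs d)$ if $d\ne0$, and any large $\mu$ if $d=0$. Fix this $\mu$. By \eqref{ident}, after shrinking $\cU$ we have
\begin{equation}\label{posdef}
\nu_1b^2+\Big(\frac{\beta_1}2+\frac{3\mu d_0}4\Big)ab+\frac{\mu\gamma}6a^2\gs a^2+b^2\quad\text{for all }a,b\in\R .
\end{equation}

\begin{thm}\label{apriori}
There is a constant $C_1$, independent of $\Lambda$, with the following property. If \eqref{boot} holds and $c_0$ and $\delta$ are small enough depending on $\Lambda$, then $\cE(T)\le C_1\delta^2L_1L_2$.
\end{thm}

\begin{proof}
Let $\psi=\p_1^{-1}w$ and $P=1-\mu\psi$. By \eqref{prim}, $\abs\psi\le A$, so Lemma \ref{small} allows us to assume $1/2\le P\le2$. Also $\p_1P=-\mu(w-\bar w)$, and \eqref{eq} gives
\[
\psi_t=-\big(\gamma w^2+d_0w_{11}-\gamma\overline{w^2}\big)-(G-\bar G)+\p_2\p_1^{-1}\Pi+\p_1^{-1}f .
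\]
We have the identity
\begin{equation}\label{id}
\frac12\int_\Sigma Pw^2\Big|_{t=T}=\br{Pww_t}-\frac\mu2\br{w^2\psi_t}+\delta^2\br{Pw^2}=I_1+I_2+I_3+I_4+\delta^2\br{Pw^2}.
\end{equation}
Here $I_1,\dots,I_4$ collect the contributions of $\gamma w^2+d_0w_{11}$, $G$, $\Pi$ and $f$, respectively.

\emph{Step 1 -- The conservative terms.} We have $w\p_1(\gamma w^2+d_0w_{11})=\p_1J$, with $J=\frac{2\gamma}3w^3+d_0(ww_{11}-\frac12w_1^2)$. Hence
\[
I_1=-\mu\br{(w-\bar w)J}+\frac\mu2\br{w^2(\gamma w^2+d_0w_{11}-\gamma\overline{w^2})}.
\]
Using $\br{ww_1^2}=-\frac12\br{w^2w_{11}}$ and $\br{\bar ww_1^2}=-\br{\bar www_{11}}$, we obtain
\[
I_1=-\mu\Big\langle\frac\gamma6w^4+\frac{3d_0}4w^2w_{11}\Big\rangle-\frac{\mu\gamma}2\br{w^2\overline{w^2}}+\mu\Big\langle\bar w\Big(\frac{2\gamma}3w^3+\frac{3d_0}2ww_{11}\Big)\Big\rangle .
\]
The second term is nonpositive. The third is $O(\norm{\bar w}_4N^{3/2})$ by H\"older's inequality.

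\emph{Step 2 -- The streamwise dissipative terms.} Since $G$ is negligible,
\[
I_2=\br{\p_1(Pw)G}+\frac\mu2\br{w^2(G-\bar G)}=\br{Pw_1G}+O(\ep N^2).
\]
We insert the formula for $G$ and integrate by parts in the terms containing $w_{111}$ and $\p_1\rho_1$. Note that $\p_1(Pw_1)=Pw_{11}-\mu(w-\bar w)w_1$, and that $(w-\bar w)w_1$ is negligible by \eqref{interp}. Therefore
\[
\br{Pw_1G}=\delta\br{Pw_1^2}-\nu_1\br{Pw_{11}^2}+\beta_1\br{Pww_1^2}+O(\ep N^2).
\]
By \eqref{interp}, replacing $P$ by $1$ in the second and third terms costs $O(AN^2)$. Thus
\[
I_2\le-\nu_1\norm{w_{11}}^2-\frac{\beta_1}2\br{w^2w_{11}}+2\delta\norm wN+C(A+\ep)N^2 .
\]

\emph{Step 3 -- The transverse terms and the force.} Integration by parts in $x_2$ gives
\[
I_3=-\br{Pw_2\Pi}+\mu\br{w\,\Pi\,\p_1^{-1}w_2}+\mu\br{ww_2\,\p_1^{-1}\Pi}.
\]
Apply \eqref{prim} and the Cauchy--Schwarz inequality on each line. The last two terms are then $O(A\norm{w_2}\norm\Pi)$, so
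\[
I_3\le-\frac g3\norm{w_2}^2+C(A+\ep)N^2 .
\]
In the same way, $\abs{I_4}\ls(1+A)\norm w\norm f\ls\delta^2\norm w\le\delta N$.

\emph{Step 4 -- Conclusion.} Insert these bounds in \eqref{id} and use \eqref{posdef} with $a=w^2$ and $b=w_{11}$. The terms $\delta^2\br{Pw^2}$ and $\delta^2\norm w^2+\delta^2$ are both $O((\delta\norm w+\delta)N)$. We obtain
\[
\norm{w(T)}_{L^2(\Sigma)}^2+N^2\ls(A+\ep)N^2+\norm{\bar w}_4N^{3/2}+(\delta\norm w+\delta)N .
\]
By Lemma \ref{small}, the first two terms on the right can be absorbed when $c_0$ and $\delta$ are small. Hence $\cE(T)\ls\delta^2\norm w^2+\delta^2$.

Finally, $\br1=L_1L_2/(2\delta^2)$, and so
\[
\delta^2\norm w^2\le\delta^2\br1^{1/2}\norm{w^2}\le\delta(L_1L_2)^{1/2}N\le\delta(L_1L_2)^{1/2}\cE(T)^{1/2}.
\]
Young's inequality completes the proof.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
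By \eqref{data}, after increasing $C_1$ we have $\cE(t)\le C_1\delta^2L_1L_2$ for $t\le1$. Suppose that $w$ has been constructed for $t\le T$, where $T\ge1$, and that it obeys this bound there. By \eqref{supest} it is small in $L^\infty$, so \eqref{fixed} extends it to $t\le T+1$.

The new values depend only on the old ones. So \eqref{kernel} and \eqref{force} give
\[
\norm{w(t)}_{H^4(\Sigma)}^2+\norm{w(t)}_{L^\infty}^2\ls C_1\delta^2L_1L_2\quad\text{for }t\le T+1 .
\]
The additional unit of time therefore adds at most $CC_1\delta^2L_1L_2$ to $N^2$. Hence \eqref{boot} holds up to time $T+1$ with $\Lambda=C_2C_1$, for a fixed constant $C_2$.

Choose $c_0$ and $\cU$ so that Theorem \ref{apriori} applies with this $\Lambda$. It restores the bound $\cE(t)\le C_1\delta^2L_1L_2$ for all $t\le T+1$. By induction, $w$ exists for all time and obeys this bound. By Section \ref{sec_ivp}, $W(w;F)$ is the flattened form of a global strong solution that extends the given one.

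For $t\le1$ the estimates \eqref{res1} follow from \eqref{data}. For $t\ge1$ we have $\eta=w$, and they follow from \eqref{kernel}, \eqref{force}, \eqref{supest} and the relation $u\circ\Phi=\mathcal Av$. The estimate \eqref{res2} follows from \eqref{data} and the bound on $N(t+\delta^{-2})$.
\end{proof}

\end{document}
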